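\documentclass[12pt]{amsart}
\usepackage{amssymb}
\usepackage[margin=1in]{geometry}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}{Lemma}[section]
\theoremstyle{definition}
\newtheorem{definition}{Definition}[section]
\newcommand{\Z}{\mathbb Z}

\title[Undecidability of expansivity]{A hierarchy of conveyors and the undecidability of expansivity for reversible cellular automata}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We prove that no algorithm decides whether a reversible one-dimensional cellular automaton is expansive. This answers a question recorded in Kari's survey \cite{K} and left open by Kari and Lukkarila \cite{KL}. The result holds over every fixed alphabet with at least two letters, and for the automorphisms of every fixed infinite irreducible shift of finite type.

The automaton comes from a hierarchy of macrotiles maintained by one deterministic local rule. The scheme resembles the one by which Ivanov-Pogodaev and Kanel-Belov obtained a finitely presented infinite nilsemigroup. Each level of our hierarchy carries information slightly faster than the previous one. The speeds tend to a prescribed rational number, and the corresponding direction is expansive exactly when the hierarchy breaks off.

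The same construction gives an automorphism whose non-expansive slopes have an irrational supremum.
\end{abstract}

\maketitle

Keywords: reversible cellular automata, expansivity, hierarchical tilings, undecidability.

UDC: 517.938, 510.53. MSC: 37B15, 37B10, 68Q80, 03D35.

\tableofcontents

\section{Introduction}

An automorphism $F$ of a subshift $X\subset A^{\Z}$ is \emph{expansive} if there is $\rho$ such that, for any distinct $x,y\in X$, the sequences $F^kx$ and $F^ky$ differ on $[-\rho,\rho]$ for some $k\in\Z$. The automorphisms of $X=A^{\Z}$ are the reversible cellular automata. Our main result is the following.

\medskip
{\bf Theorem.} {\it Fix an infinite irreducible shift of finite type $X$, for example $\{0,1\}^{\Z}$. No algorithm decides, from the local rule of an automorphism of $X$, whether it is expansive.}
\medskip

Sections \ref{known} and \ref{tools} review the earlier work and give the auxiliary statements we need. Section \ref{conv} describes one level of the hierarchy. Section \ref{hier} joins the levels and completes the proof.

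\section{Earlier work on expansivity}\label{known}

The decision problem appears in \cite{K}; see also \cite{B}. For invertible linear automata over $\Z/m\Z$ there is an explicit criterion \cite{MM}. The closest negative result is due to Kari and Lukkarila \cite{KL}. They proved the undecidability of \emph{left} expansivity, which asks that a vertical strip of the space-time diagram determine the half-plane on one given side of it. Kopra \cite{Ko} proved that the Lyapunov exponents of reversible automata are uncomputable. These results do not control both half-planes at once, and to our knowledge the two-sided problem has remained open even with the alphabet as part of the input. Positive expansivity is a different property, which no automorphism of an infinite subshift has, and we do not consider it.

Expansive directions of $\Z^2$-actions were introduced by Boyle and Lind \cite{BL}. Hochman \cite{H} used a hierarchy of simulations to realise any prescribed direction as the only non-expansive one. Guillon and Zinoviadis \cite{Z} realised every nonempty effectively closed set of non-expansive directions in a two-dimensional shift of finite type. In those constructions the automaton acts on a specially built space of correctly formed rows. Our space is given in advance, so the incorrectly formed rows must be controlled too.

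We write $(\sigma x)_i=x_{i+1}$. Sequences \emph{agree} on a real interval if they coincide at its integer points. An irreducible shift of finite type is conjugate to the shift of bi-infinite edge paths in a finite strongly connected graph \cite[Chapter 2]{LM}. We assume throughout that $X$ is such an edge shift. The next two lemmas are of a standard kind (compare \cite{BL,CFK}), and we include their proofs.

\begin{lemma}[On a finite certificate]\label{cert}
An automorphism $F$ of $X$ is expansive if and only if there are integers $\rho,K\ge0$ with the following property: whenever $F^kx$ and $F^ky$ agree on $[-\rho,\rho]$ for all $|k|\le K$, the points $x,y$ agree at $\rho+1$ and at $-\rho-1$.
\end{lemma}

\begin{proof}
Suppose that $\rho$ witnesses expansivity and no $K$ works. A limit of counterexamples gives distinct points whose orbits agree on $[-\rho,\rho]$, a contradiction. Conversely, the property and its translates extend the agreement of two orbits on $[-\rho,\rho]$ to all of $\Z$, one column at a time.
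\end{proof}

For given $\rho,K$ the property is a finite check. So the expansive automorphisms form a recursively enumerable set.

\begin{definition}
Let $H$ be a bijection of a space of sequences indexed by $\Z$, and let $w\ge0$. We call $H$ \emph{$w$-bounded} if there is a constant $C$ such that, for all $x,y$, all $i\in\Z$ and all integers $\ell\ge0$:

(a) if $x,y$ agree on $[i,\infty)$, then $H^\ell x,H^\ell y$ agree on $[i+w\ell+C,\infty)$;

(b) if $x,y$ agree on $(-\infty,i]$, then $H^{-\ell}x,H^{-\ell}y$ agree on $(-\infty,i-w\ell-C]$.

We call $w$ a \emph{blind slope} of $H$ if there are $x\ne y$ and $C$ such that $H^\ell x,H^\ell y$ agree on $[w\ell+C,\infty)$ for every $\ell\in\Z$.
\end{definition}

\begin{lemma}[On slopes]\label{slopes}
Let $G$ be an automorphism of $X$, let $p,q$ be positive integers, and put $F=\sigma^pG^q$.

1) If $G$ is $w$-bounded for some $w<p/q$, then $F$ is expansive.

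2) If $p/q$ lies in the closure of the set of blind slopes of $G$, then $F$ is not expansive.
\end{lemma}

\begin{proof}
1) Choose $k\ge1$ with $(p-wq)k\ge C+1$. By (a), the symbol $(F^kx)_j$ depends only on the restriction of $x$ to $[j+1,\infty)$. By (b), $(F^{-k}x)_j$ depends only on the restriction to $(-\infty,j-1]$. Both also depend only on the restriction to $[j-R,j+R]$, for some $R\ge1$. Two paths that agree at a position can be spliced there. Hence the first symbol depends only on $[j+1,j+R]$ and the second only on $[j-R,j-1]$. So two $F$-orbits that agree on $[-R,R]$ at all times also agree on the two neighbouring columns, and by induction everywhere.

2) Suppose that $F$ is expansive, and take $\rho,K$ from Lemma \ref{cert}. Choose a blind slope $w$ such that $\varepsilon=qw-p$ satisfies $|\varepsilon|K<1$, and let $x,y$ witness it. Let $b_k$ be the rightmost position where $F^kx$ and $F^ky$ differ. Then $b_k-\varepsilon k\le C$ for all $k\in\Z$.

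Apply the certificate at time $k$ to the window $[b_k+1,b_k+2\rho+1]$. It gives $k'$ with $|k'-k|\le K$ and $b_{k'}\ge b_k+1$. Passing from $k$ to $k'$ increases $b_k-\varepsilon k$ by at least $1-|\varepsilon|K>0$. Repeating this step contradicts the upper bound.
\end{proof}

The first part will handle halting machines and the second part non-halting ones.

\section{Earlier work on hierarchical constructions}\label{tools}

Ivanov-Pogodaev and Kanel-Belov \cite{IK} start from square complexes in which a macrotile of each level is assembled from macrotiles of the level below. Words code paths on these complexes. The colouring is deterministic: two adjacent sides of a square determine the other two, and the defining relations carry out this replacement. As a result, finitely many rules let a one-dimensional word unfold around itself macrotiles of higher and higher levels. A word that fails to fit the hierarchy is sent to zero.

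Our construction resembles this scheme, although we use none of the theorems of \cite{IK}. A row of a space-time diagram takes the place of a path, and the local rule takes the place of the relations. A reversible automaton has no zero, so defects need another treatment. We turn information back at every defect. A defect then cannot help information to keep up with a moving observer.

The hierarchy itself will be produced by self-reference, as in \cite{Ga,DRS}. For this we use standard facts about functions computable in logarithmic space \cite[Chapter 4]{AB}. They are closed under composition. They include addition, subtraction and comparison of binary numbers, extraction of subwords, and lookup in a table given in the input. A logarithmic-space predicate is computed by an everywhere halting machine with a read-only input tape and one binary work tape.

Since every configuration is allowed, our computations cannot assume that their memory is initially blank. The remedy comes from catalytic computation \cite{BC,BCKLS}. The version below, which pushes register values along edges, is close to \cite{CP}.

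\begin{definition}
A \emph{branching program of order $m$} has node set $\{0,1\}^m$, an initial node $v_*$, and a set of accepting nodes. Each node $v$ has a Boolean variable $z_{q(v)}$ and two successors $v^0,v^1$. Given $z$, start at $v_*$ and move from $v$ to $v^b$, where $b=z_{q(v)}$. The \emph{value} $f(z)$ is $1$ if the node reached after $2^m$ moves is accepting, and $0$ otherwise.
\end{definition}

Take a target bit, distinct from the variables, and working bits $y_{\tau,v}$ for $0\le\tau\le2^m$ and all nodes $v$. Bits are added modulo $2$, and brackets denote truth values. Let $U$ be the sequence of gates
$$
y_{\tau+1,v^b}\ \leftarrow\ y_{\tau+1,v^b}+[z_{q(v)}=b]\,y_{\tau,v}\qquad(0\le\tau<2^m,\ b\in\{0,1\}),
$$
in the lexicographic order of $(\tau,v,b)$. The reversed sequence is $U^{-1}$. Let $V$ have one gate for each node $v$: it adds $y_{2^m,v}$ to the target if $v$ is accepting, and does nothing otherwise. Let $E$ flip $y_{0,v_*}$.

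\begin{lemma}[On computing with arbitrary memory]\label{dirty}
For all initial values of all bits, the circuit
\begin{equation}\label{eight}
U,\ V,\ U^{-1},\ E,\ U,\ V,\ U^{-1},\ E
\end{equation}
adds $f(z)$ to the target and leaves the other bits unchanged.
\end{lemma}

\begin{proof}
For fixed $z$, the map $U$ is linear in $y$. So $U,V,U^{-1}$ restores $y$ and adds a linear form $\Lambda_z(y)$ to the target. Let $\delta$ be the unit vector at $(0,v_*)$. The whole circuit restores $y$ and adds $\Lambda_z(y)+\Lambda_z(y+\delta)=\Lambda_z(\delta)$. By induction on $\tau$, the vector $U\delta$ has exactly one nonzero entry with first index $\tau$, at the node reached after $\tau$ moves. Thus $\Lambda_z(\delta)=f(z)$.
\end{proof}

This lemma is what makes our simulation exact on all configurations.

\section{Conveyors}\label{conv}

The plan is as follows. A stream of bits passes through a row of stationary cells, and each cell applies a small periodic circuit to it. Together, $N$ consecutive cells apply a map $H$ to the stream. If $H$ moves information forward along the stream, then this information travels faster than the stream does. In this section we compute its speed. In the next one, $H$ will itself be an automaton of the same kind.

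Fix $N\ge2$ and a power of two $P\ge4$. A \emph{layer} is given by a residue $j\in\Z/P\Z$ and a permutation $\gamma$ of $\{0,1\}^4$. It acts on $\{0,1\}^{\Z}$ by applying $\gamma$ to the positions $j',\dots,j'+3$ for every $j'\equiv j\pmod P$. A \emph{program} is a list of layers $L_a=(j_a,\gamma_a)$, $0\le a<N$. Its \emph{product} is $H=L_{N-1}\circ\dots\circ L_0$.

A \emph{cell} consists of an address $a$, a clock $c\in\Z/P\Z$, four \emph{line bits} $b_0,b_1,b_2,b_3$, and a \emph{return bit} $r$. The address is an arbitrary binary number of a fixed length, long enough to allow the value $N$. Cells $i$ and $i+1$ are \emph{linked} if
$$
a_i,a_{i+1}<N,\qquad a_{i+1}\equiv a_i+1\pmod N,\qquad c_{i+1}\equiv c_i+4\pmod P.
$$
The \emph{conveyor} of the program is the cellular automaton $G$ that applies the following rules in order.

\medskip
{\bf Rule 1}: in every cell with $a<N$ and $c=j_a$, apply $\gamma_a$ to the line bits.

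\medskip
{\bf Rule 2}: in every cell, move the contents around the cycle $b_0\to b_1\to b_2\to b_3\to r\to b_0$.

\medskip
{\bf Rule 3}: in every linked pair, exchange $r$ of the left cell with $b_0$ of the right cell.

\medskip
{\bf Rule 4}: subtract $1$ from every clock.

\medskip
Each rule is invertible and preserves the links. Hence $G$ is reversible, and both $G$ and $G^{-1}$ have radius $1$. A \emph{chain} is an interval of at least two cells in which all neighbours are linked. Along a maximal chain, Rules 2 and 3 move the line bits one place to the right and the return bits one cell to the left. At each end of the chain the two tracks are joined. Nothing crosses a missing link.

\subsection{Information travelling along one chain}

Consider a chain containing cell $0$, whose clock at time $0$ is $c_0\in[0,P)$. A \emph{run} on the chain assigns values to its line bits at all times $t\in\Z$, so that each step consists of Rule 1 followed by a move of one place to the right. The bits entering at the left end are unrestricted. Every orbit of $G$ with these addresses and clocks gives a run.

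Give the bit $b_k$ of cell $i$ at time $t$ the \emph{label}
\begin{equation}\label{label}
\lambda=4i+k-t+c_0 .
\end{equation}
A moving bit keeps its label. Let $\xi^i_\lambda$ be the value with which the bit labelled $\lambda$ enters cell $i$, and $\xi^{i+1}_\lambda$ the value with which it leaves. We call the sequences $\xi^i\in\{0,1\}^{\Z}$ the \emph{streams} of the run.

\begin{lemma}[On streams]\label{streams}
Runs correspond bijectively to families of streams with $\xi^{i+1}=L_{a_i}\xi^i$ for all cells $i$ of the chain. While the bit labelled $\lambda$ is in cell $i$, its value is $\xi^i_\lambda$ or $\xi^{i+1}_\lambda$. Which of the two it is depends only on its place in the cell, the address and the clock.
\end{lemma}

\begin{proof}
The clock of a cell is the label of its bit $b_0$ modulo $P$. So Rule 1 acts in cell $i$ exactly when the cell holds the labels $j',\dots,j'+3$ with $j'\equiv j_{a_i}$. These groups of labels are disjoint, and each occupies the cell at exactly one time. A bit therefore keeps its entering value until its group, if any, is processed, and keeps its leaving value afterwards. This gives the relation between the streams. It also defines a unique run from any family satisfying that relation.
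\end{proof}

\begin{lemma}[On the change of speed]\label{speed}
Let $0\le w<4N$ and $w'=N/(4N-w)$.

1) If $H$ is $w$-bounded, then $G$ is $w'$-bounded.

2) If $w$ is a blind slope of $H$, then $w'$ is a blind slope of $G$.
\end{lemma}

\begin{proof}
The product of the layers of $k$ consecutive cells of a chain has the form $BH^\ell B'$, where $0\le\ell\le k/N$ and each of $B,B'$ is a product of fewer than $N$ layers. A layer or its inverse spreads a disagreement by at most three positions. The constants $C_1,C_2,\dots$ below depend only on $N$, $P$, $w$ and the constant in the hypothesis on $H$.

\medskip
{\bf Condition (a).} Let configurations $x,y$ agree on the cells $i\ge0$. Their addresses and clocks there agree at all times. Let $[0,h]$, with $h\le\infty$, be the longest interval starting at $0$ in which all neighbours are linked. The cells beyond $h$ evolve independently of the others and always agree. So we may assume $h\ge1$.

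Let $\xi^i$ be the streams of the run given by $x$ on $[0,h]$. Form a second run, with streams $\eta^i$, that follows the orbit of $x$ at times $t\le0$ and the orbit of $y$ at times $t\ge0$. It is a run because the two states on $[0,h]$ coincide at time $0$. By \eqref{label}, $\xi^0$ and $\eta^0$ agree on $[P,\infty)$. By Lemma \ref{streams} and condition (a) for $H$, the streams $\xi^i$ and $\eta^i$ agree on $[wi/N+C_1,\infty)$. Hence, for $t\ge0$, the line bits of cell $i$ agree in $G^tx$ and $G^ty$ whenever
\begin{equation}\label{front}
4i-t\ge wi/N+C_2,\qquad\text{that is,}\qquad i\ge w'(t+C_2).
\end{equation}

Now consider the return bit of cell $i\le h$ at time $t$. Either it was a return bit of a cell in $[i,h]$ at time $0$, or it is determined by the line bits of cell $h$ at some time in $[0,t)$. Condition \eqref{front} persists when $i$ increases and $t$ decreases. So under \eqref{front} the return bits agree as well.

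\medskip
{\bf Condition (b).} Let $x,y$ agree on the cells $i\le0$. Let $[h,0]$, with $h\ge-\infty$, be the longest interval ending at $0$ in which all neighbours are linked. The cells to the left of $h$ always agree, and we may assume $h\le-1$. This time the second run follows $y$ at times $t\le0$ and $x$ at times $t\ge0$. The streams $\xi^1,\eta^1$ leaving cell $0$ then agree on $(-\infty,0]$. By condition (b) for $H$, the streams $\xi^i,\eta^i$ agree on $(-\infty,wi/N-C_3]$. Hence, for $t\ge0$, the line bits of cell $i$ agree in $G^{-t}x$ and $G^{-t}y$ whenever
$$
4i+t\le wi/N-C_4,\qquad\text{that is,}\qquad i\le-w'(t+C_4).
$$
The return bit of cell $i$ at time $-t$ either is a return bit in $[h,i]$ at time $0$, or becomes the bit $b_0$ of cell $h$ at some time in $(-t,0]$. The last inequality persists when $i$ and $t$ decrease, so the return bits agree too. This proves 1).

\medskip
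{\bf Blind slopes.} Let $\xi\ne\eta$ witness the blind slope $w$. Link all the cells by putting $a_i=i\bmod N$ and $c_i=4i\bmod P$, and set all return bits to zero. The initial streams $\xi^0=\xi$ and $\eta^0=\eta$ extend uniquely to families as in Lemma \ref{streams}. They give two distinct orbits of $G$. Since $\xi^{\ell N}=H^\ell\xi$ and $\eta^{\ell N}=H^\ell\eta$, the streams $\xi^i,\eta^i$ agree on $[wi/N+C_5,\infty)$ for all $i\in\Z$. As in \eqref{front}, the two orbits agree in cell $i$ at time $t\in\Z$ whenever $i\ge w'(t+C_6)$.
\end{proof}

\subsection{Passing to a given shift}

\begin{lemma}[On transferring a conveyor]\label{transfer}
Let $X$ be infinite. From the program of a conveyor $G$ one can compute an integer $d\ge1$ and an automorphism $\widetilde G$ of $X$ with the following properties. If $G$ is $w$-bounded, then $\widetilde G$ is $dw$-bounded. If $w$ is a blind slope of $G$, then $dw$ is a blind slope of $\widetilde G$.
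\end{lemma}

\begin{proof}
The graph is not a single cycle, so some vertex has two different first-return loops $\alpha,\beta$. Let $J$ be the number of possible cells. Code them by the loops
$$
\alpha\alpha\,\beta^{j}\,\alpha\,\beta^{J+1-j}\qquad(1\le j\le J),
$$
which have a common length $d$. An occurrence of one of them in a point of $X$ is a \emph{block}. Cut the point at its visits to the chosen vertex; every block is then a sequence of whole pieces. A block contains $\alpha\alpha$ only at its beginning, and it ends with $\beta$. So different blocks are disjoint. Consequently, replacing the words in the blocks by other code words gives a point of $X$ with blocks in exactly the same places.

Let $\widetilde G$ apply Rules 1--4 to the cells coded by the blocks, where linked blocks are also required to abut. All other coordinates stay fixed. This is an automorphism with a computable local rule. On points made entirely of blocks it reproduces $G$, which proves the claim about blind slopes.

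Call a maximal sequence of abutting blocks a \emph{row}. A row evolves like the configuration of $G$ obtained by completing it with cells of address $N$. Let $x,y\in X$ agree on $[0,\infty)$. They have the same blocks inside $[0,\infty)$, and the same rows beginning at positions $\ge d$. These rows evolve identically. Any other block inside $[0,\infty)$ belongs to the row through the unique block that begins in $[0,d)$. The two versions of this row, in $x$ and in $y$, agree from that block onwards. Condition (a) for $G$, applied to their completions, gives condition (a) for $\widetilde G$ with $dw$ in place of $w$. Exchanging left and right in this argument gives (b).
\end{proof}

\section{Assembling the hierarchy}\label{hier}

A conveyor \emph{of level $n$} has parameters
\begin{equation}\label{param}
P_n=2^{n+5},\qquad N_n=(2^n+1)(2^{n+1}+1)=2^{2n+1}+2^{n+1}+2^n+1,
\end{equation}
and addresses of $2n+2$ bits. Its cells are all the binary words of length $3n+12$. We take $n\ge n_*$, where $n_*\ge40$ is a sufficiently large absolute constant. Turing machines $M$ below have a binary tape and start on the empty input.

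\subsection{A program for the next level}

A \emph{toggle} is specified by a bit number $k$, a side (left or right), and a \emph{control function} $f$ of the contents $z$ of two adjacent cells. We require that $f$ not depend on bit $k$ of either cell. For every pair of adjacent cells simultaneously, the toggle adds $f(z)$ to bit $k$ of the cell on the specified side.

\begin{lemma}[On decomposition into toggles]\label{toggles}
A conveyor of level $n$ is a product of $n+C_0$ toggles, with $C_0$ an absolute constant. The bit number and side of the $i$-th toggle do not depend on the program, and are computable in logarithmic space from $(1^n,i)$. Its control value is computable in logarithmic space from $(1^n,i,z)$ and the layer, if any, addressed by the left cell of $z$.
\end{lemma}

\begin{proof}
The transpositions along the edges of the cube $\{0,1\}^4$ generate its symmetric group. Each of them flips one bit under a condition on the other three. So there is a fixed sequence of bit numbers along which every $\gamma$ factors into such conditional flips, some possibly trivial. Fix these factorizations and add the condition ``$a<N_n$ and $c=j_a$''. This gives Rule 1.

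An exchange of two bits consists of three additions. This gives Rule 2 and, after multiplying the added bits by the link condition, Rule 3. For Rule 4, go through the $n+5$ clock bits from the highest to the lowest, and flip each one if all the lower ones are zero. All these conditions use only addition, comparison and fixed finite tables.
\end{proof}

Let $e$ be the code of a machine with a read-only input tape and a binary work tape. We define a program $\Pi(e,M,n)$ of level $n$. If $M$ halts within $\lfloor\log_2n\rfloor$ steps, all its layers are identities. Otherwise put
$$
P=P_n,\qquad s=3n+15,\qquad m=4\lfloor n/16\rfloor,
$$
and proceed as follows.

\medskip
{\bf Layout.} The positions $[jP,jP+s)$ of the stream hold the $j$-th cell of level $n+1$. All other positions are \emph{spare}. We describe a circuit for the cells $0$ and $1$. Its working bit $y_{\tau,v}$ is the spare position $P/2+4+2^m\tau+v$, with $v$ read as a binary number. This position is less than $P$. The four spare positions starting at $P/2$ are called \emph{ports}.

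\medskip
{\bf Branching programs.} Consider the $i$-th toggle of level $n+1$, with bit number $k$. The variables are the bits of the two cells, except for the two bits numbered $k$. Give the machine $e$ the input
\begin{equation}\label{input}
(e,M,1^{n+1},i,z),
\end{equation}
where $z$ is written bit by bit, with zeros in the two excluded places.

A node $v\in\{0,1\}^m$ describes a configuration of $e$ by four fields of $m/4$ bits: the state, the two head positions, and the work tape. If the input head is on a variable, this is the variable of $v$, and $v^b$ is the next configuration when its value is $b$. Otherwise $v$ is assigned the first variable, and $v^0=v^1$ is the next configuration. If a next configuration does not exist or does not fit the fields, we use $v$ itself. The initial and accepting nodes are those of $e$. Suppose that $e$ halts on \eqref{input} and all its configurations fit. Then none of them repeats before it halts, so the value of the branching program is the answer of $e$.

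\medskip
{\bf Gates.} For each $i$ in turn, write down the circuit \eqref{eight} for this branching program. Its target is bit $k$ of the cell on the side of the toggle. Pad each of its eight parts to $2^{2m+1}$ gates with identities. Every gate involves at most three positions, and at most one of them is not spare. So these positions are distinct modulo $P$, and we may execute each gate simultaneously with all its translates by multiples of $P$.

\medskip
{\bf Layers.} To execute a gate, exchange its positions with distinct ports, apply the gate at the ports as one layer, and undo the exchanges. Each exchange concerns two positions $\mu<\nu$ with $\nu-\mu<P$. It is the product of the adjacent exchanges
$$
(\mu,\mu+1),\ \dots,\ (\nu-2,\nu-1),\ (\nu-1,\nu),\ (\nu-2,\nu-1),\ \dots,\ (\mu,\mu+1).
$$
Each adjacent exchange, repeated with period $P$, is a layer. The translates of $[\mu,\nu]$ are disjoint, so these layers perform the required exchange in every period. We allot to a gate eight stages of $2P$ layers each: three for the exchanges, one for the gate, three for undoing, and one idle. Unused layers are identities.

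\medskip
{\bf Estimate of the number of layers.} Pad the list of toggles to a power of two not exceeding $4n$. The number of layers is then at most
$$
4n\cdot2^{2m+4}\cdot16P\le n\,2^{3n/2+15}\le2^{2n+1}\le N_n.
$$
Complete the list to length $N_n$ with identities. This defines $\Pi(e,M,n)$.

\begin{lemma}[On finding a layer]\label{uniform}
The $a$-th layer of $\Pi(e,M,n)$ is computable in logarithmic space from $(e,M,1^n,a)$, where $a$ is written in binary.
\end{lemma}

\begin{proof}
The input has length at least $|e|+|M|+n$, so $M$ can be run for $\lfloor\log_2n\rfloor$ steps in logarithmic space. If it has not halted, we compose the following four operations.

1) All the paddings are to powers of two. So the binary word $a$ splits into fields that give the toggle, the part of \eqref{eight}, the gate within the part, the stage, and the place within the stage. If $a$ lies beyond the list, the layer is the identity.

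2) In a part $U$ the gate field is $(\tau,v,b)$, and in a part $U^{-1}$ it is the bitwise complement of $(\tau,v,b)$. In a part $V$ it gives $v$ or indicates padding. Find which symbol or variable of \eqref{input} stands at the head position recorded in $v$. One lookup in the table of $e$ then gives $v^b$ and tells whether $v$ is accepting.

3) Compute the positions involved in the gate, by concatenating and adding binary numbers.

4) Compute the layer at the given place of the given stage. By the displayed product of adjacent exchanges, this takes a bounded number of comparisons, additions and subtractions.

Each operation is computable in logarithmic space, and hence so is their composition.
\end{proof}

{\bf Remark.} This procedure inspects a single transition of $e$ and never runs $e$. For that reason the self-reference in the next lemma is not circular.

\begin{lemma}[On the hierarchy]\label{tower}
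From $M$ one can compute an integer $n_0\ge n_*$ and, uniformly in $n\ge n_0$, programs of level $n$ whose products $H_n$ and conveyors $G_n$ have the following properties.

1) If $M$ halts within $\lfloor\log_2n\rfloor$ steps, then $H_n$ is the identity.

2) Otherwise $H_n$ acts as $G_{n+1}$ on the cells stored in the stream, and fixes every spare bit.
\end{lemma}

\begin{proof}
By Lemmas \ref{toggles} and \ref{uniform}, there is a single logarithmic-space machine which, on input $(e,M,1^n,i,z)$, returns the $i$-th control value of the conveyor of $\Pi(e,M,n)$. From now on let $e$ be the code of this machine, and use the programs $\Pi(e,M,n)$. Part 1) holds by definition.

The inputs \eqref{input} have length $O(n+|M|)$. So each field of a configuration of $e$ needs $O(\log(n+|M|))$ bits, with an absolute implied constant. We can therefore compute $n_0$ such that $\lfloor n/16\rfloor$ bits suffice for all $n\ge n_0$. For such $n$, the $i$-th branching program computes the $i$-th control function of $G_{n+1}$.

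The translates of the $i$-th circuit have disjoint sets of working bits. The only other bits they change are the bits numbered $k$. Each of these is the target of one translate and a variable of none. So Lemma \ref{dirty} applies to all the translates simultaneously. They perform the $i$-th toggle of $G_{n+1}$ and restore the spare bits. Composing over $i$ gives 2).
\end{proof}

{\bf Remark.} Draw a fully linked diagram of $G_n$ in the coordinates $(i,\lambda)$. It is tiled by $N_n\times P_n$ rectangles, each of which stands for one cell of $G_{n+1}$ during one step. These rectangles are the macrotiles of our hierarchy.

\subsection{The limiting speed}

Put
$$
f_n(w)=\frac{N_n}{4N_n-P_nw},\qquad u_n=\frac{2^n+1}{2^{n+2}}.
$$
Since $P_n\le N_n$, the function $f_n$ is strictly increasing on $[0,1]$, maps $[0,1]$ into $[1/4,1/3]$, and has derivative at most $1/9$ there. The parameters \eqref{param} were chosen so that $P_nu_{n+1}/N_n=4/(2^n+1)$. Therefore
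\begin{equation}\label{fixed}
f_n(u_{n+1})=u_n .
\end{equation}

\begin{lemma}[On descending one level]\label{descent}
Suppose that case 2) of Lemma \ref{tower} holds at level $n$, and let $0\le w\le1$. If $G_{n+1}$ is $w$-bounded, then $G_n$ is $f_n(w)$-bounded. If $w$ is a blind slope of $G_{n+1}$, then $f_n(w)$ is a blind slope of $G_n$. Moreover, $f_n(0)$ is a blind slope of $G_n$.
\end{lemma}

\begin{proof}
The stored cells are spaced $P_n$ positions apart, and the spare bits are fixed. So the first hypothesis makes $H_n$ a $P_nw$-bounded map, and the second makes $P_nw$ a blind slope of $H_n$. Two streams that differ in one spare bit show that $0$ is a blind slope of $H_n$. Now apply Lemma \ref{speed}.
\end{proof}

Everything is now in place for the main result.

\begin{theorem}\label{main}
Let $X$ be an infinite irreducible shift of finite type. From a Turing machine $M$ one can compute an automorphism $F_M$ of $X$ that is expansive if and only if $M$ halts. Consequently, expansivity of automorphisms of $X$ is $\Sigma^0_1$-complete, and in particular undecidable.
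\end{theorem}

\begin{proof}
Take $n_0$ and the conveyors $G_n$ from Lemma \ref{tower}. Apply Lemma \ref{transfer} to $G_{n_0}$ to obtain $d$ and $\widetilde G$. Put
$$
F_M=\sigma^p\,\widetilde G^{\,q},\qquad p=d(2^{n_0}+1),\quad q=2^{n_0+2},
$$
so that $p/q=du_{n_0}$. For $K\ge n_0$ let $\Phi_K=f_{n_0}\circ\dots\circ f_K$. By \eqref{fixed}, $\Phi_K(u_{K+1})=u_{n_0}$. Hence
\begin{equation}\label{gap}
0<u_{n_0}-\Phi_K(0)\le9^{-(K-n_0+1)}.
\end{equation}

Suppose that $M$ halts. Let $K\ge n_0$ be the first level at which case 1) of Lemma \ref{tower} holds. The identity $H_K$ is $0$-bounded, so $G_K$ is $f_K(0)$-bounded by Lemma \ref{speed}. By Lemma \ref{descent}, $G_{n_0}$ is $\Phi_K(0)$-bounded. Thus $\widetilde G$ is $d\Phi_K(0)$-bounded, and $d\Phi_K(0)<p/q$ by \eqref{gap}. By the first part of Lemma \ref{slopes}, $F_M$ is expansive.

Suppose that $M$ does not halt. Then Lemma \ref{descent} applies at every level, and $\Phi_K(0)$ is a blind slope of $G_{n_0}$ for every $K$. The numbers $d\Phi_K(0)$ are therefore blind slopes of $\widetilde G$, and they tend to $p/q$ by \eqref{gap}. By the second part of Lemma \ref{slopes}, $F_M$ is not expansive.

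Membership in $\Sigma^0_1$ follows from Lemma \ref{cert}.
\end{proof}

{\bf Corollary.} {\it For expansive reversible automata on two letters, the least value of $\rho+K$ in Lemma \ref{cert} is not bounded by any computable function of the radius.}

\medskip
Indeed, such a bound would reduce expansivity to a finite search.

A change of parameters gives one more result. It bears on the questions about irrational slopes in \cite{B,CFK}.

\begin{theorem}\label{irr}
Every infinite irreducible shift of finite type has an automorphism $T$ for which
$$
\theta(T)=\sup\{p/q:\ p,q\ge1,\ \sigma^pT^q\text{ is not expansive}\}
$$
is an irrational number.
\end{theorem}

\begin{proof}
The proofs of Lemmas \ref{toggles}--\ref{descent}, and the estimates on $f_n$, use only that $2^{2n+1}\le N_n<2^{2n+2}$ and that $N_n$ is computable in logarithmic space from $1^n$. So we may take $N_n=2^{2n+1}$ instead. Let $M$ never halt, and put $T=\widetilde G$.

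The nested intervals $f_n\circ\dots\circ f_K([0,1])$ shrink to a point $\theta_n\in[1/4,1/3]$, and $\theta_n=f_n(\theta_{n+1})$. Every conveyor is $1$-bounded, because it and its inverse have radius $1$. By Lemmas \ref{descent} and \ref{transfer}, for every $K$ the map $T$ is $d\Phi_K(1)$-bounded and has the positive rational blind slope $d\Phi_K(0)$. Lemma \ref{slopes} now gives $\theta(T)=d\theta_{n_0}$.

We have $\theta_{n+1}=2^{n-4}(4-1/\theta_n)$. If $\theta_n=p/q$ in lowest terms, then $\theta_{n+1}$ is rational with denominator dividing $p$, and $p<q$. Denominators cannot decrease forever, so $\theta_{n_0}$ is irrational.
\end{proof}

{\bf Comment on the origin of the ideas.}
The scheme of a deterministic hierarchy with separately treated defects also appears in \cite{IK}. Self-referential hierarchies are due to G\'acs \cite{Ga} and to Durand, Romashchenko and Shen \cite{DRS}. Obtaining a slope as a limit through nested simulations is the method of Hochman \cite{H} and of Guillon and Zinoviadis \cite{Z}. Markers and tracks joined at defects go back to \cite{BLR,KR}; see also \cite{GS}. Lemma \ref{dirty} belongs to catalytic computation. The step added here is to place the simulated automaton in the moving stream. Lemma \ref{speed} then controls all configurations, including defective ones, in both directions of time.

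\section{Further questions and considerations}

The automorphisms $F_M$ use longer and longer blocks as $M$ grows. It is natural to ask whether finitely many automorphisms suffice.

\medskip
{\bf Question 1.} {\it Is there a finitely generated group of reversible automata in which one cannot decide whether a given word in the generators is expansive?}
\medskip

The number constructed in Theorem \ref{irr} is computable, and the contractions $f_n$ approximate it very quickly.

\medskip
{\bf Question 2.} {\it Which positive real numbers equal $\theta(T)$ for an automorphism $T$ of a full shift? Are they all computable?}
\medskip

Finally, Jalonen and Kari \cite{JK} raise the following question. Our reduction does not apply to it, since it produces a non-expansive automaton whenever the machine runs forever.

\medskip
{\bf Question 3.} {\it Is topological conjugacy decidable for cellular automata that are known to be expansive?}

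\end{document}
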